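\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Sbb}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bd}{\partial}
\newcommand{\mC}{\mathcal C}
\newcommand{\mE}{\mathcal E}
\newcommand{\mL}{\mathcal L}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title[Equivariant Steklov optimisation in genus zero]{Equivariant Steklov optimisation in genus zero and free boundary minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

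\begin{abstract}
We prove that every effective action of a finite group on a compact genus zero surface with boundary is realised by an embedded free boundary minimal surface in the unit three-ball. The surface maximises the first Steklov eigenvalue among invariant metrics. This settles the equivariant realisation problem in genus zero, previously solved for a list of reflection groups. We then study the maximisers with $N$ rings of $m$ holes and at most two polar holes. As $m\to\infty$ they converge to a uniquely determined stack of catenoids, and we compute the term of order $1/m$ in their area. In particular, the critical drum and the cake stand are limits of smooth embedded free boundary minimal surfaces.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Free boundary minimal surfaces with prescribed symmetry}

A minimal surface in the unit ball $\B^3$ has \emph{free boundary} if it meets $\Sp=\bd\B^3$ orthogonally along its boundary. Fraser and Schoen~\cite{FS} discovered that such surfaces arise from metrics maximising the normalised first Steklov eigenvalue
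\[
\bar\sigma_1(M,g)=\sigma_1(M,g)\,\mathrm{Length}_g(\bd M),
\]
and that in genus zero the resulting surfaces are embedded in $\B^3$. Karpukhin, Kusner, McGrath and Stern~\cite{KKMS} developed an equivariant version of this theory and used it to realise every orientable topological type.

Let $M$ be a compact connected surface of genus zero with non-empty boundary, and let a finite group $G$ act on it smoothly and effectively. The \emph{equivariant realisation problem} asks whether $M$ has a free boundary minimal embedding in $\B^3$ on which $G$ acts by ambient isometries. The answer is positive for a list of actions of reflection groups~\cite[Theorem 1.3]{KKMS}. The list contains all actions of the Platonic reflection groups and most actions of the prismatic ones, and its authors point out that it is not exhaustive. Particular actions have also been realised by gluing~\cite{FPZ,KZ,CSW}. Our first result solves the problem for all groups and all actions. Set
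\[
S(M,G):=\sup\{\bar\sigma_1(M,g)\colon g\text{ is $G$-invariant}\}.
\]

\begin{theorem}\label{thm:main}
For every pair $(M,G)$ as above, $S(M,G)$ is attained by a smooth metric. Its first eigenfunctions define a free boundary minimal embedding $\Phi\colon M\to\B^3$, equivariant with respect to a faithful representation $G\to O(3)$. The area of the image is $\frac12S(M,G)<4\pi$.
\end{theorem}

\subsection{Stacks of catenoids}

The limits of these surfaces are described by the Steklov transmission problem of Karpukhin and Noutchegueme~\cite{KN}, in which the spectral parameter sits on curves inside the surface. The critical metrics of that problem correspond to singular surfaces called free curve minimal surfaces. We need the rotationally symmetric ones, with boundary allowed as in~\cite{CO}.

\begin{definition}\label{def:stack}
Let $N\ge0$, $k\in\{0,1,2\}$ and $N+k\ge2$. A \emph{stack with $N$ rings and $k$ horns} consists of $N+k$ distinct horizontal circles on $\Sp$, pieces of catenoids joining consecutive circles, and flat disks spanning $2-k$ of the two extreme circles. An extreme circle without a disk is met orthogonally by the adjacent catenoid, which is called a \emph{horn}. Along each of the other $N$ circles, the \emph{rings}, the sum of the two conormals is normal to $\Sp$.
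\end{definition}

We write $R_i$ for the radius of the $i$-th ring and $\psi_i$ for the common angle that the two sheets make there with $\Sp$.

\begin{theorem}\label{thm:stack}
Up to an isometry, there is exactly one stack $\mC(N,k)$ with $N$ rings and $k$ horns. Its area is strictly increasing in $N$ and in $k$, and $0<\psi_i<\pi/2$ for all rings.
\end{theorem}

For $k=0$ this is due to Kapouleas and Zou~\cite{KZ} and to~\cite{KN}. Several stacks with horns were constructed by Chen and Osting~\cite{CO}. In the terminology of these papers, $\mC(2,0)$ is the \emph{critical drum}, $\mC(1,1)$ is the \emph{cake stand} and $\mC(1,2)$ is the \emph{wheel}.

\subsection{Desingularisation}

Kapouleas and Zou~\cite{KZ} showed that $\mC(N,0)$ is a limit of smooth free boundary minimal surfaces when $N$ is large. Carlotto, Schulz and Wiygul~\cite{CSW} proved the same for the wheel. Chen and Osting~\cite{CO} recently computed families of surfaces with $m$ holes on each of several parallels, and observed numerically that they approach stacks at the rate $1/m$. They leave both the convergence and the rate unproved, and note that no desingularisation of the drum or of the cake stand is known.

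For a finite set $X\subset\Sp$, let $M_X$ be the complement of small equal disks centred at the points of $X$. Put $H(x)=-x\log x-(1-x)\log(1-x)$.

\begin{theorem}\label{thm:rings}
Fix $N\ge1$ and $k\in\{0,1,2\}$ with $N+k\ge2$. For $m\ge3$, let $X_m$ consist of $k$ poles and the vertices of $N$ regular $m$-gons inscribed in distinct parallels. Let $G_m\subset O(3)$ be any finite group which preserves $X_m$ and the vertical axis and contains the rotation by $2\pi/m$. Let $\Sigma_m$ be a surface given by Theorem~\ref{thm:main} for $(M_{X_m},G_m)$. Then, up to isometries, $\Sigma_m\to\mC(N,k)$ as varifolds and smoothly inside the open ball. Moreover,
\begin{equation}\label{eq:rate}
\area(\Sigma_m)=\area(\mC(N,k))-\frac{2\pi}{m}\sum_{i=1}^N R_i^2\,H(\sin^2\psi_i)+o\Big(\frac1m\Big).
\end{equation}
\end{theorem}

The polygons may be rotated arbitrarily relative to each other, so the theorem covers prisms, antiprisms, pyramids, bipyramids and stacked rings.

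\begin{remark}
We do not claim that $G$ is the full symmetry group of the surface in Theorem~\ref{thm:main}, nor that the maximiser is unique. Theorem~\ref{thm:rings} applies to every maximiser.
\end{remark}

\subsection{Plan of the paper}

Our starting point is the induction on the number of parallels in~\cite[Section 5]{KN}. There a new parallel is added with zero weight, the maximum principle shows that this weight cannot be optimal, and the resulting strict monotonicity excludes degenerations. We carry this argument over to symmetric configurations of holes. Strict monotonicity under adding holes, and its relation for strips to the separation of points by eigenfunctions, go back to~\cite{KKMS}. Varying the conformal class as well, so that only conformal maps have to be considered, is an idea of Petrides~\cite{Pet2}.

Section~\ref{sec:prel} contains preliminaries and a criticality lemma. Strict monotonicity is proved in Section~\ref{sec:mono}, and Theorem~\ref{thm:main} in Section~\ref{sec:exist}. Section~\ref{sec:rot} treats the rotationally symmetric transmission problem. In Section~\ref{sec:hom} we compare it with the Steklov problem on a slit cylinder and prove Theorem~\ref{thm:rings}. The uniqueness of stacks is proved in Appendix~\ref{app}.

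\section{Preliminaries}\label{sec:prel}

\subsection{Eigenvalues of measures}

Let $M$ be a compact surface with a conformal structure, and let $\mu$ be a Radon measure of mass $|\mu|$ which is not concentrated at one point. Following~\cite{Kok}, put
\[
E(u)=\int_M|du|^2,\qquad \Var_\mu(u)=\min_c\int|u-c|^2d\mu,
\]
\[
\lambda_1(M,\mu)=\inf_{u\in C^\infty(M)}\frac{E(u)}{\Var_\mu(u)},\qquad\bar\lambda_1(M,\mu)=|\mu|\,\lambda_1(M,\mu).
\]
The main example is the length measure on a finite union $\Gamma\supset\bd M$ of disjoint smooth closed curves. The eigenfunctions are then harmonic in $M\setminus\Gamma$. They satisfy $\bd_nu=\lambda u$ on $\bd M$ and $\bd_{n_1}u+\bd_{n_2}u=\lambda u$ on the interior curves. This is the Steklov problem if $\Gamma=\bd M$, and the transmission problem if $\bd M=\varnothing$.

For an invariant conformal class $c$, let $S(M,G,c)$ be the supremum of $\bar\sigma_1$ over smooth invariant metrics in $c$.

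\begin{lemma}\label{lem:smooth}
If $\mu$ is an invariant measure on $\bd M$, then $\bar\lambda_1(M,\mu)\le S(M,G,c)$.
\end{lemma}

\begin{proof}
Assume that $|\mu|=1$ and $\lambda:=\lambda_1(M,\mu)>0$. We first check that $\mu$ is a bounded functional on $H^1(M)$. Otherwise there are smooth $u_j\to0$ in $H^1$ with $\int u_j\,d\mu=1$, and then $u_j\to1$ in $L^2(\mu)$. For any smooth $\varphi$ we get $\Var_\mu(\varphi)=\lim\Var_\mu(\varphi u_j)=0$, which is impossible.

Fix an invariant $g\in c$ and a smooth flow $\phi_s$ on $M$ that rotates each boundary component at constant speed with period $1$. Let $K_\delta$ be an even mollifier. The measure $\mu_\delta=\int K_\delta(s)\phi_{s*}\mu\,ds+\delta\,ds_g$ is invariant and has a smooth positive density. With $\bar u=\int u\,d\mu$,
\begin{multline*}
\int(u-\bar u)^2d\mu_\delta=\int K_\delta(s)\Big[\Var_\mu(u\circ\phi_s)+\Big(\int(u\circ\phi_s-u)\,d\mu\Big)^2\Big]ds\\+\delta\int_{\bd M}(u-\bar u)^2ds_g.
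\end{multline*}
Since $\phi_{s*}\mu\to\mu$ in $H^1(M)^*$ as $s\to0$, the right-hand side is at most $(\lambda^{-1}+o(1))E(u)$, uniformly in $u$.
\end{proof}

\subsection{Surfaces of genus zero}\label{sec:genus0}

We use the following two known results.

\begin{theorem}[{\cite[Theorem 1.13]{KKMS}, see also~\cite{Pet1}}]\label{thm:conf}
Suppose that $S(M,G,c)>2\pi$, or that no point of $M$ is fixed by the whole group $G$. Then $S(M,G,c)$ is attained by an invariant metric.
\end{theorem}

The boundary density of this metric is $|\bd_n\Psi|$ for a free boundary harmonic map $\Psi$. It is smooth, and positive by the Hopf lemma, so the metric can be taken smooth.

\begin{theorem}[{\cite[Theorem 2.3 and Proposition 8.1]{FS}}]\label{thm:FS}
Let $M$ have genus zero and at least two boundary components. A branched free boundary minimal immersion of $M$ into a ball by first Steklov eigenfunctions spans a three-dimensional subspace and is an embedding.
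\end{theorem}

By Koebe's theorem, every conformal structure on a genus zero surface is that of a \emph{circle domain}, the complement of disjoint round disks in $\Sp$. Its automorphisms are M\"obius transformations, and a finite M\"obius group is conjugate to a subgroup of $O(3)$. Hence every pair $(M,G)$ has the form $(M_X,G)$ with $G\subset O(3)$ and $X$ invariant. We write $S(X)=S(M_X,G)$.

A finite group acting on a closed disk is conjugate to a subgroup of $O(2)$. So the complement of any invariant family of disjoint smooth closed disks in $\Sp$ is equivariantly diffeomorphic to $M_X$, where $X$ is an invariant set with one point in each disk. We call such an $X$ a set of \emph{centres}.

\subsection{Criticality conditions}\label{sec:crit}

Let a compact group $G$ act isometrically on $(M,\Gamma,g)$. Normalise $g$ so that $\lambda_1=1$, and let $\Lambda$ be the length of $\Gamma$ and $\mE$ the first eigenspace. Below $\|\cdot\|$ is the $H^1(M)$-norm.

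\begin{definition}
A \emph{minimal eigenmap} is an equivariant weakly conformal map $\Phi\colon M\to\R^d$ with components in $\mE$ and with $|\Phi|=1$ on $\Gamma$. For a quadratic form $p$ on $\mE$ we put $p(\Phi)=\sum_ip(\Phi_i)$.
\end{definition}

Along $\Gamma$ the normal derivatives of $\Phi$ have equal lengths and add up to $\Phi$. Hence $\Phi$ is non-constant on each component of $M\setminus\Gamma$, and the maximum principle gives
\begin{equation}\label{eq:inside}
|\Phi|<1\quad\text{on }M\setminus\Gamma.
\end{equation}

Put $Q(u)=E(u)-\int_\Gamma u^2$. For a smooth invariant symmetric $2$-tensor $h$, let $E_t$, $ds_t$ and $\Lambda_t$ refer to the metric $g+th$. Then
\begin{equation}\label{eq:var}
E_t(u)-\frac{\Lambda}{\Lambda_t}\int_\Gamma u^2ds_t=Q(u)+t\,q_h(u)+O(t^2)\|u\|^2.
\end{equation}
Here, with $e$ the unit tangent to $\Gamma$,
\[
q_h(u)=-\int_M\Big\langle du\otimes du-\tfrac12|du|^2g,h\Big\rangle-\frac12\int_\Gamma h(e,e)\Big(u^2-\frac1\Lambda\int_\Gamma u^2\Big).
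\]

\begin{lemma}\label{lem:HB}
Let $p$ be an invariant quadratic form on $\mE$ such that $p(\Phi)>0$ for every minimal eigenmap $\Phi$. Then $q_h+p$ is positive definite on $\mE$ for some invariant $h$, which may be chosen to vanish near a given invariant finite set.
\end{lemma}

\begin{proof}
Suppose that the affine space $\{q_h+p\}$ misses the cone of positive definite forms. By the separation theorem there is a non-zero positive semidefinite $A$ on $\mE$ with $\tr(Aq_h)=0$ for all invariant $h$ and $\tr(Ap)\le0$. After averaging, $A$ is invariant. Apply $A^{1/2}$ to an orthonormal basis of $\mE$ to obtain an equivariant map $\Phi$, and scale it so that $\int_\Gamma|\Phi|^2=\Lambda$.

We have $q_h(\Phi)=0$ for invariant $h$, and hence for all $h$ by averaging. Tensors supported away from $\Gamma$ show that $\Phi$ is weakly conformal. General tensors then give $|\Phi|=1$ on $\Gamma$. So $\Phi$ is a minimal eigenmap with $p(\Phi)\le0$, a contradiction.

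Finally, the functions in $\mE$ are Lipschitz, so cutting off $h$ near finitely many points changes $q_h|_{\mE}$ arbitrarily little.
\end{proof}

\begin{lemma}\label{lem:pert}
Let $q_h+p$ be positive definite on $\mE$, and let $p_t=p'+\sum_{j=1}^J\ell_{j,t}^2$. Here $p'$ is a bounded quadratic form on $H^1(M)$ and the $\ell_{j,t}$ are linear functionals with $t\|\ell_{j,t}\|^2\to0$ as $t\downarrow0$. If $p_t\to p$ on $\mE$, then for some $c>0$ and all small $t>0$,
\[
Q(u)+t\,q_h(u)+t\,p_t(u)\ge ct\|u\|^2\qquad\text{whenever }\int_\Gamma u=0.
\]
\end{lemma}

\begin{proof}
Write $u=u_1+w$ with $u_1\in\mE$ and $w\perp\mE$ in $L^2(\Gamma)$. Then $Q(u)=Q(w)\ge c\|w\|^2$. The functionals $\ell_{j,t}$ are uniformly bounded on $\mE$. So the other two terms add up to at least
\[
ct\|u_1\|^2-o(\sqrt t)\|u_1\|\|w\|-O(t)\|w\|^2,
\]
and the claim follows.
\end{proof}

Take $p=p_t=0$. If there is no minimal eigenmap, the two lemmas and~\eqref{eq:var} show that $g+th$ has a larger normalised eigenvalue than $g$. Therefore \emph{a metric maximising $\bar\lambda_1$ among invariant metrics has a minimal eigenmap}, cf.~\cite[Section 4]{KN} and~\cite{FS,KKMS}.

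\section{Strict monotonicity}\label{sec:mono}

In each construction below we produce a surface $M_t$ with a measure $\mu_t$, and a linear map $u\mapsto\hat u$ from $H^1(M_t)$ to $H^1(M)$. We prove that
\begin{equation}\label{eq:goal}
E_{M_t}(u)-\frac{\Lambda}{|\mu_t|}\int u^2d\mu_t\ge Q(\hat u)+t\,q_h(\hat u)+t\,p_t(\hat u)-o(t)\|\hat u\|^2,
\end{equation}
and that the left-hand side is positive if $\hat u=0$ and $u\ne0$. By Lemma~\ref{lem:pert}, the left-hand side is then positive definite on the hyperplane $\int_\Gamma\hat u=0$ for small $t$. The min-max principle gives $\bar\lambda_1(M_t,\mu_t)>\Lambda$.

\subsection{Adding curves and holes}

\begin{proposition}\label{prop:add}
In the setting of Section~\ref{sec:crit}, perform one of the following operations.
\begin{enumerate}
\item Add to $\Gamma$ an invariant closed curve disjoint from it.
\item Remove small disks around a finite orbit $Gx\subset M\setminus\Gamma$, and add their boundaries to $\Gamma$.
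\end{enumerate}
Then the new pair carries an invariant metric with $\bar\lambda_1>\Lambda$.
\end{proposition}

\begin{proof}
(1) Let $\nu$ be the uniform probability measure on the new curve, and put $p_t(u)=p(u)=\Lambda^{-1}\int_\Gamma u^2-\int u^2d\nu$. By~\eqref{eq:inside}, $p(\Phi)=1-\int|\Phi|^2d\nu>0$ for every minimal eigenmap. Take $h$ from Lemma~\ref{lem:HB}, $\mu_t=ds_t+t\nu$ and $\hat u=u$. Then~\eqref{eq:goal} follows from~\eqref{eq:var}.

(2) On $\mE$ put
\[
p(u)=\frac1\Lambda\int_\Gamma u^2-\frac1{|Gx|}\sum_{y\in Gx}u(y)^2,
\]
so that $p(\Phi)=1-|\Phi(x)|^2>0$. Take $h$ from Lemma~\ref{lem:HB}, vanishing near $Gx$. Choose equivariant conformal coordinates $e^{-s+i\theta}$, $s\ge0$, on disks around $Gx$ where $h=0$. Extend $p$ to a bounded form $p_t=p'$ on $H^1(M)$ by replacing $u(y)$ with the mean of $u$ over the circle $s=0$.

Let $L=t^{-1/3}$, and obtain $M_t$ from $(M,g+th)$ by removing the disks $\{s>L\}$. Let $\nu$ be the uniform probability measure on the circles $\{s=L\}$, and set $\mu_t=ds_t+t\nu$. Let $\hat u$ be equal to $u$ outside $\{s>0\}$ and harmonic inside, and put $v=u-\hat u$ on the cylinders $\{0\le s\le L\}$.

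Since $v=0$ at $s=0$, we have $\int v^2d\nu\le L\,E(v)$. For $s\ge L$ we have $|d\hat u|\le Ce^{-s}\|\hat u\|$ in the cylindrical metric. Integrating by parts in the cross term between $\hat u$ and $v$ gives
\[
E_{M_t}(u)\ge E_t(\hat u)+\tfrac12E(v)-o(t)\|\hat u\|^2.
\]
Moreover,
\begin{align*}
t\int u^2d\nu&\le t(1+L^{-1})\int\hat u^2d\nu+tL(1+L)E(v)\\
&\le\frac t{|Gx|}\sum_{y\in Gx}\hat u(y)^2+o(t)\|\hat u\|^2+o(1)E(v).
\end{align*}
Together with~\eqref{eq:var}, these inequalities give~\eqref{eq:goal} with the extra term $\frac14E(v)$ on the right.

In both cases $\mu_t$ has a smooth positive invariant density, so it is the length measure of an invariant metric in the same conformal class.
\end{proof}

\subsection{Splitting a hole}

Let $G\subset O(3)$ be finite, and let $x\in X$ have stabiliser $G_x$. Let $y$ be a point close to $x$ with $J:=|G_xy|\ge2$. We say that $X'=(X\setminus Gx)\cup Gy$ is obtained from $X$ by \emph{splitting}.

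\begin{proposition}\label{prop:split}
If $S(X)$ is attained and $X'$ is obtained from $X$ by splitting, then $S(X')>S(X)$.
\end{proposition}

\begin{proof}
Let $g$ be a maximiser on $M=M_X$. If $M$ is a disk, take the round one. Every minimal eigenmap is injective. This is clear for the round disk, and follows from Theorem~\ref{thm:FS} otherwise.

The bisectors of consecutive rays from $x$ through $G_xy$ form a $G_x$-invariant set of $J$ equally spaced directions. They determine points $x_1,\dots,x_J$ on the boundary of the hole around $x$. Mark the same directions on the boundary of a round disk with the linear action of $G_x$, and remove small conformal half-disks around the marked points. We call the result the \emph{hub}. Place the hub in the hole and join it by a strip to each $x_j$, and do the same equivariantly along $Gx$. This cuts each of these holes into $J$ sectors and produces $M_{X'}$.

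On $\mE$ put
\[
p(u)=\sum\min_c\sum_{j=1}^J(u(x_j)-c)^2,
\]
where the outer sum is over the holes in $Gx$. By injectivity, $p(\Phi)>0$ for every minimal eigenmap. Take $h$ from Lemma~\ref{lem:HB}, vanishing near all the points $x_j$. Choose equivariant conformal coordinates $e^{-s+i\theta}$, $s\ge0$, $0\le\theta\le\pi$, on half-disks around them where $h=0$.

Let $L=t^{-1/2}$. Obtain $M_t$ from $(M,g+th)$ by removing $\{s>L+1/t\}$ and gluing the hubs along the cross-sections $s=L+1/t$. Let $\mu_t$ be the restriction of $ds_t$ to $\bd M\setminus\{s>L\}$. Let $\hat u$ be equal to $u$ outside $\{s>L\}$, and let it be the bounded harmonic extension with Neumann conditions inside. Then
\[
|\mu_t|=\Lambda_t-o(t),\qquad\int u^2d\mu_t\le\int_{\bd M}\hat u^2ds_t.
\]

Let $u_j(s)$ be the mean of $u$ over a cross-section of the $j$-th strip. Expand $u$ in a cosine series in $\theta$. The energy of $u$ on $\{L\le s\le L+1/t\}$ is at least
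\[
\tanh(1/t)\int_{s>L}|d\hat u|^2+\pi t\,\big(u_j(L)-u_j(L+1/t)\big)^2.
\]
The energy on the hub is at least $C^{-1}\min_c\sum_j(u_j(L+1/t)-c)^2$. Since $(\pi t)^{-1}+C\le t^{-1}$ for small $t$, the Cauchy--Schwarz inequality yields
\[
E_{M_t}(u)\ge E_t(\hat u)+t\,p_t(\hat u)-o(t)\|\hat u\|^2.
\]
Here $p_t$ is defined like $p$, with $u(x_j)$ replaced by the mean over the cross-section $s=L$. These means are functionals on $H^1(M)$ with squared norm $O(L)=o(1/t)$, and on $\mE$ they converge to the values at $x_j$. So Lemma~\ref{lem:pert} applies and~\eqref{eq:goal} holds. If $\hat u=0$, the left-hand side of~\eqref{eq:goal} is the energy of $u$. By Lemma~\ref{lem:smooth}, $S(X')\ge\bar\lambda_1(M_t,\mu_t)>S(X)$.
\end{proof}

\section{Existence of maximisers}\label{sec:exist}

\subsection{Comparison of configurations}

\begin{lemma}\label{lem:compare}
Let $\{V_i\}$ be an invariant family of disjoint smooth closed disks in $\Sp$, with set of centres $X'$. Let $X$ be an invariant set which meets the interior of every $V_i$, with $|X|>|X'|$. Suppose that $S$ is attained for all sets with fewer than $|X|$ points. Then $S(X)>S(X')$.
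\end{lemma}

\begin{proof}
For each orbit of disks, choose a disk $V_i$ with centre $x_i$ and a point $y\in X$ in its interior. The stabiliser of $V_i$ acts on it linearly in suitable coordinates, and it contains $G_y$. If $G_y$ is the whole stabiliser, then $y$ is also a centre of $V_i$. Otherwise we move $y$ along a ray towards $x_i$, and see that replacing $Gx_i$ by $Gy$ is a splitting up to an equivariant isotopy.

These replacements turn $X'$ into a subset of $X$. We then add the remaining orbits of $X$ one at a time. Since $|X|>|X'|$, at least one splitting or addition occurs. Each of them strictly increases $S$, by Propositions~\ref{prop:split} and~\ref{prop:add}(2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We show by induction on the number $b$ of boundary components that $S:=S(M,G)$ is attained. It is finite, since $S\le8\pi$ by~\cite{Kok}. For $b=1$ the round disk is a maximiser, by Weinstock's inequality. Let $b\ge2$.

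\emph{Step 1: the limit of a maximising sequence.} Represent a maximising sequence by circle domains $\Omega_n$ with invariant probability measures $\mu_n$ on $\bd\Omega_n$. Passing to a subsequence, we may assume that the embedding $G\subset O(3)$ does not depend on $n$. The conformal barycentre of $\mu_n$ is unique~\cite{DE}, so it is fixed by $G$. After a M\"obius transformation commuting with $G$, we therefore have $\int x\,d\mu_n=0$.

Along a subsequence $\mu_n\rightharpoonup\mu$, and the holes converge. The measure $\mu$ has centre of mass $0$, so it is not a Dirac mass and no hole exhausts the sphere. Hence each hole converges to a point or to a closed round disk. Let $\Omega_\infty$ be the complement of the limit disks of positive radius. For every Lipschitz function $u$ on $\Sp$, passing to the limit gives
\begin{equation}\label{eq:limit}
S\Var_\mu(u)\le\int_{\Omega_\infty}|du|^2.
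\end{equation}
In particular $\Omega_\infty\ne\varnothing$, so any two limit disks meet in at most one point.

\emph{Step 2: the limit surface.} Apply~\eqref{eq:limit} to logarithmic cut-off functions at a point $x$. We get $\mu(x)(1-\mu(x))=0$, so $\mu$ has no atoms. It is therefore carried by the open circular arcs in $\bd\Omega_\infty$ between the tangency points. Each arc bounds exactly one component of $\Omega_\infty$.

Let $U$ be a component. A smooth function on $\overline U$ that vanishes near the tangency points extends to a Lipschitz function on $\Sp$ that vanishes on the other components. Take this function to be a logarithmic cut-off, tending to $1$ away from the tangency points. Then~\eqref{eq:limit} shows that the arcs of $U$ have measure $0$ or $1$. So $\mu$ lives on the boundary of one component $U$, which must be invariant.

Each of the $b'$ components of $\Sp\setminus U$ contains a limit disk. Map $U$ conformally onto a circle domain $\Omega'$, on which $G$ then acts. The map extends analytically across the open arcs, and takes $\mu$ to an invariant measure $\mu'$ without atoms. By~\eqref{eq:limit}, $S\Var_{\mu'}(u)\le E(u)$ for all $u\in C^\infty(\overline{\Omega'})$ vanishing near a certain finite set. Logarithmic cut-offs remove the last restriction. If $c'$ is the conformal class of $\Omega'$, Lemma~\ref{lem:smooth} gives
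\begin{equation}\label{eq:upper}
S\le S(\Omega',G,c').
\end{equation}

\emph{Step 3: there is no degeneration.} Remove thin invariant collars of $\bd\Omega'$. What remains corresponds to a domain in $U$ whose complement consists of $b'$ disjoint smooth disks $V_i$. Let $X'$ be their set of centres, so that $S\le S(X')$ by~\eqref{eq:upper}. For large $n$, each $V_i$ contains a hole of $\Omega_n$. If $b'<b$, apply Lemma~\ref{lem:compare} with $X$ the set of centres of the holes of $\Omega_n$. We obtain $S=S(X)>S(X')$, a contradiction.

Thus $b'=b$, and the holes converge to $b$ disjoint disks. So $U=\Omega_\infty$ is equivariantly diffeomorphic to $M$, and $S(M,G,c')=S$.

\emph{Step 4: conclusion.} Suppose that $G$ fixes a point $x\in\Sp$. Lemma~\ref{lem:compare}, applied to a single large disk centred at $x$, gives $S>2\pi$. So Theorem~\ref{thm:conf} applies whether or not $G$ has a fixed point, and $S$ is attained. This completes the induction.

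By Section~\ref{sec:crit}, a maximiser has a minimal eigenmap. It is an embedding in $\B^3$ by Theorem~\ref{thm:FS}, or the equatorial disk if $b=1$. Its area is $\frac12E(\Phi)=\frac12S$. Adding one more orbit of holes increases $S$ strictly, so $S<8\pi$. \qed

\section{Rotationally symmetric maximisers}\label{sec:rot}

Let $n=N+k\ge1$ and $z_1<\dots<z_n$. Attach to $[z_1,z_n]\times\Sbb^1$ exactly $2-k$ of the half-cylinders $\{z\le z_1\}$ and $\{z\ge z_n\}$, each completed by a point to a disk. If $k=1$ we put the boundary at the bottom. On the resulting surface $M$ let
\[
\Gamma=\bigcup_i\{z=z_i\},\qquad\mu=\sum_ia_i\,d\theta|_{\{z=z_i\}},\quad a_i>0.
\]
Up to conformal equivalence, every $\Sbb^1$-invariant metric on $(M,\Gamma)$ is described by such parameters $\omega=(z,a)$. Put $T(N,k)=\sup_\omega\bar\lambda_1(M,\mu)$.

For $\ell=0,1$, let $f_\ell(\omega)$ be the lowest positive normalised eigenvalue on functions of the form $F(z)e^{i\ell\theta}$. Higher Fourier modes have eigenvalues strictly larger than $f_1$, so $\bar\lambda_1=\min(f_0,f_1)$. By Sturm--Liouville theory these eigenvalues are simple, and hence smooth in $\omega$. The eigenfunction $F$ is positive for $\ell=1$. For $\ell=0$ it is strictly monotone on $[z_1,z_n]$, see~\cite[Proposition B.1]{KN}.

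\begin{proposition}\label{prop:rot}
The supremum $T(N,k)$ is attained and is strictly increasing in $N$ and in $k$. If $n\ge2$, then the following hold.
\begin{enumerate}
\item Up to translation and scaling the maximiser $\omega_*$ is unique, and every maximising sequence converges to it.
\item One has $f_0(\omega_*)=f_1(\omega_*)=T(N,k)$, and the first eigenspace has dimension $3$.
\item A minimal eigenmap $\Phi=(R(z)e^{i\theta},Z(z))$ parametrises a stack with $N$ rings and $k$ horns, of area $\frac12T(N,k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $n$, as in~\cite{KN}. For $n=1$ there are no parameters. By Proposition~\ref{prop:add} with $G=\Sbb^1$, adding a ring or a polar hole to a maximiser with fewer circles strictly increases the value.

Take a maximising sequence of mass $1$, in which we allow circles to coincide. We may assume that the weights converge and that the gaps $z_{i+1}-z_i$ converge in $[0,\infty]$. Suppose that a gap tends to infinity. Testing with a function that is linear across it shows that the weight on one of its sides tends to zero. So, after a translation, all the limiting weight sits on circles that converge. The cylinder cannot collapse to a circle, since then $f_1\to0$.

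Discard the circles of zero limiting weight, and close any end whose boundary circle was discarded by a disk. This can only increase the energy. Using fixed test functions, we see that the limit has $\bar\lambda_1\ge T(N,k)$. If a circle was discarded or two circles merged, the limit has fewer rings or fewer horns. This contradicts strict monotonicity. Hence the limit is a maximiser.

Let $n\ge2$. Up to an isometry, a minimal eigenmap has the form $(Re^{i\theta},Z)$, where $R$ and $Z$ are first eigenfunctions of the two modes or zero. Conformality reads $R'^2+Z'^2=R^2$, so $R\not\equiv0$. If $Z\equiv0$, then $R(z_1)=R(z_2)$ and $R'$ vanishes somewhere, which is also impossible. This proves (2).

We may take $Z$ increasing. The pieces of the image are then catenoids and flat disks, and the eigenvalue equation on $\Gamma$ gives the angle conditions of Definition~\ref{def:stack}. This proves (3). The stack is unique by Proposition~\ref{prop:unique}. It determines the gaps and the weights, so (1) follows.
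\end{proof}

Theorem~\ref{thm:stack} follows from Propositions~\ref{prop:rot} and~\ref{prop:unique}.

\section{Homogenisation along rings}\label{sec:hom}

Fix $N$ and $k$ as in Theorem~\ref{thm:rings}, and write $T=T(N,k)$. Normalise $\omega_*$ so that $\lambda_1=1$. Put $F_0=Z$, $F_1=R$ and $\kappa_\ell=T^{-1}\int F_\ell^2d\mu$, so that $\kappa_0+\kappa_1=1$. Since $q_h(\Phi)=0$ for all $h$, the function
\[
\mL=\kappa_0f_0+\kappa_1f_1
\]
has a critical point at $\omega_*$. The dilation $z\mapsto(1+s)z$ divides $f_0$ by $1+s$. Hence the derivative of $f_0-f_1$ in the direction of dilations does not vanish at $\omega_*$.

\subsection{Slit cylinders and correctors}

Given $\omega$, phases $\theta_i$ and numbers $\alpha_i\in(0,\pi/2)$, cut $M$ along the arcs
\[
\{z=z_i,\ |\theta-\theta_i|\le2\alpha_i/m\}\pmod{2\pi/m}
\]
on each ring. Denote the slit surface by $\Omega$. We say that a measure $\mu$ on $\bd\Omega$ has \emph{weights} $a$ if it is invariant under the rotation by $2\pi/m$ and its mass on the $i$-th circle is $2\pi a_i$. The functions $F(z)e^{i\ell\theta}$, $\ell=0,1$, then have the same Rayleigh quotients on $\Omega$ as on $M$. Hence
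\begin{equation}\label{eq:crude}
\bar\lambda_1(\Omega,\mu)\le\min(f_0(\omega),f_1(\omega))\le T.
\end{equation}

To see the next order we use the classical potentials of a periodic grating of strips. Let $\mathcal G(w)=\log|w+\sqrt{w^2-1}|\ge0$ be the Green function of $\mathbb C\setminus[-1,1]$. Fix a small $\alpha_0>0$, and put $\alpha_i'=\max(\alpha_i,\alpha_0)$ and $\alpha_i''=\min(\alpha_i,\frac\pi2-\alpha_0)$. Near the $i$-th ring write $y=z-z_i$ and $w=\frac m2(\theta-\theta_i+\sqrt{-1}\,y)$, and set
\begin{align*}
\xi_i^0&=\frac2m\,\mathcal G\Big(\frac{\sin w}{\sin\alpha_i'}\Big),&\gamma_i'&=\frac2m\log\frac1{\sin\alpha_i'},\\
\zeta_i^0&=\frac2m\sgn(y)\,\mathcal G\Big(\frac{\cos w}{\cos\alpha_i''}\Big),&\gamma_i''&=\frac2m\log\frac1{\cos\alpha_i''}.
\end{align*}
The function $\xi_i^0$ is even in $y$. It vanishes on the slits with parameter $\alpha_i'$ and is harmonic elsewhere. The function $\zeta_i^0$ is odd in $y$. It is harmonic off the slits with parameter $\alpha_i''$, where it has zero normal derivative. Up to errors $O(m^{-1}e^{-m|y|})$, they equal $|y|+\gamma_i'$ and $y+\gamma_i''\sgn y$ respectively.

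Let $\chi(y)$ be a fixed even cut-off function with small support, equal to $1$ near $0$. Define
\[
\xi_i=\chi\,(\xi_i^0-|y|-\gamma_i'),\qquad\zeta_i=\chi\,(\zeta_i^0-y).
\]
Both belong to $H^1(\Omega)$ and are uniformly $O(1/m)$. On the slits, $\xi_i=-\gamma_i'$. The mean over $\theta$ of a harmonic function is affine in $y$, so on $\{y=0^+\}$ the means of $\xi_i$ and $\zeta_i$ are $0$ and $\gamma_i''$. Integration by parts then gives
\begin{equation}\label{eq:cell}
E(\xi_i)=4\pi\gamma_i'+O(m^{-2}),\qquad E(\zeta_i)=4\pi\gamma_i''+O(m^{-2}).
\end{equation}

Let $\omega=\omega_m\to\omega_*$. For $\ell=0,1$, let $F(z)e^{i\ell\theta}$ be the eigenfunction for $f_\ell(\omega)$, with eigenvalue $\lambda$, scaled so that $F\to F_\ell$. On the $i$-th ring put
\[
J_i=\tfrac12\big(F'(z_i^+)-F'(z_i^-)\big)=-\tfrac12\lambda a_iF(z_i),\qquad D_i=\tfrac12\big(F'(z_i^+)+F'(z_i^-)\big).
\]
Our test function is
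\[
u_\ell=e^{i\ell\theta}(F+v),\qquad v=\sum_{\text{rings}}(J_i\xi_i+D_i\zeta_i).
\]

\begin{lemma}\label{lem:test}
For any measure $\mu$ on $\bd\Omega$ with weights $a$,
\[
\frac{|\mu|\,E(u_\ell)}{\Var_\mu(u_\ell)}=f_\ell(\omega)-\frac{\delta_\ell}{\kappa_\ell}+o\Big(\frac1m\Big),
\]
where $\delta_\ell=O(1/m)$ and
\begin{equation}\label{eq:delta}
\delta_0+\delta_1=\frac{8\pi}m\sum_{\text{rings}}R_i^2\Big(\sin^2\psi_i\log\frac1{\sin\alpha_i'}+\cos^2\psi_i\log\frac1{\cos\alpha_i''}\Big)+o\Big(\frac1m\Big).
\end{equation}
\end{lemma}

\begin{proof}
We expand $E(u_\ell)-\lambda\int|u_\ell|^2d\mu$ in powers of $v$. The term of order zero vanishes.

Since $Fe^{i\ell\theta}$ is harmonic between the circles, the linear term in the energy reduces to integrals over the rings. By the values of the means of $\xi_i$ and $\zeta_i$, it equals $-8\pi\sum D_i^2\gamma_i''$. By~\eqref{eq:cell} and parity, the quadratic term in the energy is $4\pi\sum(J_i^2\gamma_i'+D_i^2\gamma_i'')+O(m^{-2})$. The boundary integral contributes
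\[
-8\pi\sum J_i^2\gamma_i'-2\lambda\sum F(z_i)D_i\int\zeta_i\,d\mu+O(m^{-2}).
\]
The total is $-\delta_\ell+O(m^{-2})$, where
\[
\delta_\ell=4\pi\sum(J_i^2\gamma_i'+D_i^2\gamma_i'')+2\lambda\sum F(z_i)D_i\int\zeta_i\,d\mu.
\]
The mean of $u_\ell$ is $O(1/m)$, so the first formula follows.

Now consider the profile $P=(R,Z)$ at a ring. Half the jump of $P'$ has length $R_i\sin\psi_i$. The average of the two values of $P'$ has length $R_i\cos\psi_i$ and is orthogonal to $P$. So the terms containing $\int\zeta_i\,d\mu$ cancel in $\delta_0+\delta_1$ up to $o(1/m)$, and we obtain~\eqref{eq:delta}.
\end{proof}

By concavity of the logarithm, the bracket in~\eqref{eq:delta} with $\alpha_i'=\alpha_i''=\alpha$ is minimal at $\alpha=\psi_i$. Its value there is $\frac12H(\sin^2\psi_i)$. We put
\[
K=4\pi\sum_{\text{rings}}R_i^2\,H(\sin^2\psi_i).
\]

We also need a compactness property. Suppose that the $\alpha_i$ stay away from $0$ and $\pi/2$. Let $B$ be a slit rectangle of width $2\pi/m$ and height $2/m$ centred at a slit, and let $\varphi_B$ be the mean of $\varphi\in H^1(B)$. Rescaling the Poincar\'e and trace inequalities gives
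\begin{equation}\label{eq:poincare}
\int_{B\cap\{y=0^\pm\}}|\varphi-\varphi_B|^2d\theta\le\frac Cm\int_B|d\varphi|^2.
\end{equation}
The same holds with $d\theta$ replaced by $|\bd_y\xi_i^0|\,d\theta$, since this density is bounded in $L^{3/2}$. In particular, a locally bounded sequence in $H^1(\Omega)$ with bounded energy has a weak limit whose two traces on each ring agree.

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
One has $S(M_{X_m},G_m)\ge T-K/m-o(1/m)$.
\end{proposition}

\begin{proof}
Take the phases $\theta_i$ of the polygons in $X_m$, and $\alpha_i=\alpha_i'=\alpha_i''=\psi_i$. Let $\omega$ be the dilation of $\omega_*$ by $1+s/m$. Let $\mu$ be uniform on the boundary circles of $M$, and equal to $\frac12a_i|\bd_y\xi_i^0|\,d\theta$ on each side of the slits.

If $G_m$ exchanges the poles, then $k\ne1$, and $\omega_*$ is symmetric under $z\mapsto-z$ by uniqueness. So in all cases $(\Omega,\mu)$ is $G_m$-invariant, and $\Omega$ is conformally a bordered surface of type $M_{X_m}$.

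Here $\int\zeta_i\,d\mu=0$, so $m\delta_\ell$ has a limit independent of $s$. Choose $s$ so that the two quotients in Lemma~\ref{lem:test} agree up to $o(1/m)$. Both are then equal to
\[
\mL(\omega)-\delta_0-\delta_1+o(1/m)=T-K/m+o(1/m).
\]
By Lemma~\ref{lem:smooth}, it remains to show that they approximate $\bar\lambda_1(\Omega,\mu)$ to this accuracy.

Put $\|\varphi\|_*^2=E(\varphi)+\int|\varphi|^2d\mu$. By~\eqref{eq:poincare}, this norm controls the $L^2$-norm on compact parts of the cylinder, uniformly in $m$. Moreover, an orthonormal family in $L^2(\mu)$ with bounded energy subconverges to an orthonormal family on $M$. The min-max principle and Proposition~\ref{prop:rot}(2) therefore give
\[
\liminf\lambda_1(\Omega,\mu)\ge1,\qquad\liminf\lambda_4(\Omega,\mu)>1.
\]

Near a ring, $F+v$ is the sum of $J_i\xi_i^0+D_i\zeta_i^0$ and a $C^1$ function of $y$ whose derivative vanishes at $0$. Hence $u_\ell$ is $C^1$ across the gaps between the slits, and on $\bd\Omega$ we have $\bd_nu_\ell\,d\theta=\lambda Fe^{i\ell\theta}d\mu$. Between the circles, with $\Delta=\bd_z^2+\bd_\theta^2$,
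\[
\Delta u_\ell=e^{i\ell\theta}(\Delta v+2i\ell\,\bd_\theta v-\ell^2v),
\]
and both $v$ and $\Delta v$ are $O(1/m)$. We integrate the middle term by parts in $\theta$, which is allowed because the slits are horizontal. This gives
\[
\Big|\int_\Omega\langle du_\ell,d\varphi\rangle-\lambda\int u_\ell\bar\varphi\,d\mu\Big|\le\frac Cm\|\varphi\|_*\qquad\text{for all }\varphi\in H^1(\Omega).
\]

The functions $u_0$, $u_1$, $\bar u_1$ transform by three different characters of the rotation group of order $m$. So each of these characters has an eigenvalue tending to $1$. These are $\lambda_1,\lambda_2,\lambda_3$, and in each of the three characters the remaining spectrum stays away from $1$. Hence $u_\ell$ is within $O(1/m)$ of an eigenfunction in the norm $\|\cdot\|_*$. Its Rayleigh quotient thus differs from the eigenvalue by $O(m^{-2})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rings}}

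Apply Koebe's circular slit theorem~\cite[Chapter VII]{Neh} to the quotient of $\Sigma_m$ by the rotation, sending the poles or polar holes to the two ends. After lifting, $\Sigma_m$ is identified with a slit cylinder $\Omega_m$, possibly with several rings at the same height. Let $\mu_m$ be the length measure of $\bd\Sigma_m$ and $\omega_m$ the corresponding parameters. By~\eqref{eq:crude} and Proposition~\ref{prop:lower},
\begin{equation}\label{eq:near}
T-C/m\le\bar\sigma_1(\Sigma_m)\le\min(f_0(\omega_m),f_1(\omega_m))\le T.
\end{equation}
Hence $\omega_m\to\omega_*$ after translations, by Proposition~\ref{prop:rot}(1).

Let $d_m=|f_0(\omega_m)-f_1(\omega_m)|$. A dilation by $1+O(d_m)$ moves $\omega_m$ to a point where $f_0=f_1$, and at that point $\mL\le T$. Since $d\mL(\omega_*)=0$, we get $\mL(\omega_m)\le T+o(d_m)$. On the other hand, \eqref{eq:near} gives $\mL(\omega_m)\ge T-C/m+\min(\kappa_0,\kappa_1)d_m$. Thus $d_m=O(1/m)$ and $\mL(\omega_m)\le T+o(1/m)$.

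Now average the two quotients of Lemma~\ref{lem:test} with the weights $\kappa_\ell$. We obtain
\[
\bar\sigma_1(\Sigma_m)\le T-\delta_0-\delta_1+o(1/m).
\]
Choose $\alpha_0$ so small that $m(\delta_0+\delta_1)>K+1$ for large $m$ whenever some $\alpha_i\notin[\alpha_0,\frac\pi2-\alpha_0]$. This is possible by~\eqref{eq:delta}, since $0<\psi_i<\pi/2$. Proposition~\ref{prop:lower} then forces $\alpha_i=\alpha_i'=\alpha_i''$ for large $m$, so $\delta_0+\delta_1\ge K/m-o(1/m)$. Therefore $\bar\sigma_1(\Sigma_m)=T-K/m+o(1/m)$, which is~\eqref{eq:rate}.

It remains to prove convergence. The embeddings $\Phi_m\colon\Omega_m\to\B^3$ are bounded, harmonic and conformal, and their energies tend to $T$. A subsequence converges smoothly away from $\Gamma$ to a weakly conformal map $\Phi_\infty$, which belongs to $H^1(M)$ by~\eqref{eq:poincare}.

By symmetry, the image of each slit has length $O(1/m)$, and so does the image of each arc of angle $2\pi/m$ on a boundary circle of $M$. The energy of $\Phi_m$ in each rectangle $B$ is also $O(1/m)$. So~\eqref{eq:poincare} shows that on each slit $\Phi_m$ is uniformly close to its mean over $B$. It follows that $|\Phi_\infty|=1$ on $\Gamma$, and that we can pass to the limit in
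\[
\int\langle d\Phi_m,d\varphi\rangle=\int\Phi_m\varphi\,d\mu_m,\qquad\varphi\in C^\infty(M).
\]
Thus the components of $\Phi_\infty$ are first eigenfunctions for $\omega_*$, and $\Phi_\infty=A\Phi$ for some matrix $A$. A linear map that is conformal on the tangent planes of a piece of catenoid is a multiple of an isometry. Since $|\Phi_\infty|=1$ on $\Gamma$, we have $A\in O(3)$.

Finally $E(\Phi_m)\to T=E(\Phi_\infty)$, so no area is lost near $\Gamma$ and the surfaces converge as varifolds. Smooth convergence inside the open ball follows from Allard's theorem. \qed

\appendix
\section{Uniqueness of stacks}\label{app}

We use the shooting method of~\cite{KZ}, see also~\cite[Appendix B]{KN}. Horns require the limiting angle $\pi/2$, so we give a direct proof of the monotonicity on which it rests.

Write points of the unit half-circle as $(R,Z)=(\sin\beta,-\cos\beta)$. Along a catenary $R=f\cosh((Z-c)/f)$, define $\phi\in(0,\pi)$ by $R_Z=\cot\phi$. Then
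\begin{equation}\label{eq:cons}
f=R\sin\phi,\qquad c=Z-f\operatorname{artanh}(\cos\phi),\qquad RR_{ZZ}=1+R_Z^2.
\end{equation}
If $\psi>0$ and $\beta+\psi<\pi$, there is one catenary leaving the point $\beta$ with $\phi=\beta+\psi$. The function $R^2+Z^2$ is strictly convex along it. So it meets the circle again exactly once, transversally, at a point $\beta'$ with $\phi=\beta'-\psi'$. This defines a smooth map $(\beta,\psi)\mapsto(\beta',\psi')$.

On the circle, $R-ZR_Z=\cos(\phi-\beta)/\sin\phi$. Along the catenary,
\begin{equation}\label{eq:support}
(R-ZR_Z)_Z=-ZR_{ZZ},
\end{equation}
so $R-ZR_Z$ increases for $Z<0$ and decreases for $Z>0$.

\begin{lemma}\label{lem:mono}
Suppose that $\psi,\psi'\le\pi/2$. If $d\beta>0$ and $d\psi\ge0$, then $d\beta'>0$ and $d\psi'>0$.
\end{lemma}

\begin{proof}
Differentiating~\eqref{eq:cons} at either endpoint gives
\[
\Big(dc-\frac cf\,df,\ \frac{df}f\Big)=W\,d\beta+V\,d\phi,\quad W=\frac{(1,\cos\beta)}{\sin\beta},\quad V=\frac{(\cos(\phi-\beta),\cos\phi)}{\sin\phi}.
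\]
Put $U=V+W$, and mark the values at the second endpoint by primes. Then
\begin{equation}\label{eq:transfer}
U\,d\beta+V\,d\psi=U'\,d\beta'-V'\,d\psi'.
\end{equation}
The vectors $V,V'$ lie in the closed right half-plane, and $U,U'$ lie in the open one. A direct computation gives $\det(V,U)=\sin\psi/\sin\phi>0$ and $\det(U',V')=\sin\psi'/\sin\phi'>0$.

The slopes of $U$ and $U'$ are the values at the two endpoints of
\[
\rho=\frac{RR_Z-Z}{R^2+Z^2+R(R-ZR_Z)}.
\]
The function $R-ZR_Z$ is non-negative at both endpoints, and hence between them by~\eqref{eq:support}. So the denominator is positive. Using~\eqref{eq:cons} we find
\[
\rho_Z=\Big(\frac{RR_Z+Z}{R^2+Z^2+R(R-ZR_Z)}\Big)^2,
\]
so that $\det(U,U')>0$. Thus $V,U,U',V'$ follow each other counterclockwise in the right half-plane. Taking the determinant of~\eqref{eq:transfer} with $V'$ and with $U'$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:unique}
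In every stack, $0<\psi_i<\pi/2$ at all rings. Up to an isometry, there is at most one stack with $N$ rings and $k$ horns.
\end{proposition}

\begin{proof}
Number all $n=N+k$ circles from the bottom. The pairs $(\beta_i,\psi_i)$ form an orbit of the map above. It starts with $\psi_1=\beta_1$ for a disk and with $\psi_1=\pi/2$ for a horn. In both cases $\beta_1+\psi_1<\pi$ forces $\beta_1<\pi/2$. It ends with $\beta_n+\psi_n=\pi$ for a disk and with $\psi_n=\pi/2$ for a horn.

The function $R-ZR_Z$ is non-negative at the start, and it has the same sign on both sides of a ring. By~\eqref{eq:support}, $\psi_i<\pi/2$ at all rings with $Z\le0$. The same argument from the top covers the other rings.

Suppose that two stacks of the same type start at $b_1<b_2$, and let $\beta_1$ range over $[b_1,b_2]$. We claim that for every $i$ the pair $(\beta_i,\psi_i)$ is defined on the whole interval, with $\psi_i\le\pi/2$, $d\beta_i>0$ and $d\psi_i\ge0$. This is clear for $i=1$.

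Assume the claim for some $i<n$. Then $\beta_i+\psi_i$ is bounded by its value at $b_2$, which is less than $\pi$. So the next pair is defined. We have $\psi_{i+1}\le\pi/2$ at $b_2$. By Lemma~\ref{lem:mono}, $d\psi_{i+1}>0$ and $d\beta_{i+1}>0$ wherever this inequality holds. Hence it holds on the whole interval, and the claim follows.

Since $n\ge2$, both $\beta_n$ and $\psi_n$ are strictly increasing. So the end condition cannot hold at both $b_1$ and $b_2$.
\end{proof}

\end{document}
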